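\documentclass{amsart}

\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ra}{\rightarrow}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent\textit{Proof.} }

\begin{document}

\title{An amenable group with indexed word problem is virtually cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated amenable group has an indexed word problem if and only if it is virtually cyclic, and deduce that no Baumslag-Solitar group has an indexed word problem. The main step is a restriction on random walks which holds in every group with an indexed word problem, amenable or not.
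\end{abstract}

\maketitle

\section{Introduction}

In this article we find all finitely generated amenable groups whose word problem is an indexed language: they are the virtually cyclic groups. So the word problem is not indexed for BS$(1,2)$, for the lamplighter group, for the Grigorchuk group, or for any solvable group that is not virtually cyclic. The main step is to show that, in any group with an indexed word problem, the probability that a random word of length $n$ represents the identity is within a polynomial factor of an exponential function of $n$. An amenable group with this property is virtually nilpotent, and a separate argument for $\Z^2$ completes the classification.

Muller and Schupp \cite{MS}, with Dunwoody \cite{Dunwoody}, proved that the groups with context-free word problem are the virtually free groups. A long-standing problem asks whether any further groups appear when context-free is replaced by indexed; see \cite{GS,CEF}. Gilman and Shapiro \cite{GS} showed that no further accessible groups appear if the language must be accepted by a deterministic nested stack automaton with limited erasing. For the smaller class of EDT0L languages, Bishop, Elder, Evetts, Gallot and Levine \cite{BEEGL} showed that even $\Z$ is excluded. Our theorem settles the problem for amenable groups. We do not settle it for all groups.

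Elder \cite{Elder} compared context-free languages with (blind) counter languages in his study of geodesics in BS$(1,2)$. He showed that 1-counter languages are context-free, and later \cite{ElderG} that the indexed languages contain the counter languages exactly when they contain the word problems of the groups $\Z^n$. The case of $\Z^2$ was raised by Gilman \cite{Gilman}, and Marsh had conjectured that this language is not indexed. Kanazawa and Salvati \cite{KS} proved that it is not tree-adjoining, and Salvati \cite{Salvati} that it is multiple context-free. Yuyama \cite{Yuyama} gives a recent account.

Two ideas are borrowed. In Section \ref{sect:random} we exchange factors between words and count, in the manner of rectangle bounds in communication complexity \cite{KN}. The words in Sections \ref{sect:word} and \ref{sect:plane} have long straight runs at many scales, an idea taken from \cite{BEEGL}. That paper, following Latteux, also proceeds by first limiting the repetition of nonterminals.

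\begin{defn}[Loop; Word problem]
Let $G$ be a group generated as a monoid by a finite set $\Sigma$. A {\em loop} is a word over $\Sigma$ that represents the identity. The {\em word problem} of $G$ is the set of all loops.
\end{defn}

\begin{defn}[Indexed grammar]
An {\em indexed grammar} has a finite set $V$ of nonterminals, one of which is the start symbol, a finite stack alphabet, and finitely many productions of the forms
\[A\ra BC,\qquad A\ra Bf,\qquad Af\ra B,\qquad A\ra s,\]
where $A,B,C\in V$, $f$ is a stack symbol and $s\in\Sigma\cup\{\epsilon\}$. In a derivation each nonterminal carries a stack $\sigma$, written with its top on the left, and the productions act by
\[A\sigma\ra B\sigma\, C\sigma,\qquad A\sigma\ra Bf\sigma,\qquad Af\sigma\ra B\sigma,\qquad A\sigma\ra s.\]
A language is {\em indexed} if it is the set of words over $\Sigma$ derived from the start symbol, with empty stack, in some such grammar.
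\end{defn}

For example, $\{a^nb^na^n\}$ is indexed: push $n$ symbols, then hand the stack to three nonterminals, each of which writes one letter for each symbol it pops. Indexed languages include the context-free languages and are closed under inverse homomorphism \cite{Aho}. So having an indexed word problem does not depend on $\Sigma$, and passes to finitely generated subgroups.

\begin{defn}[Return probability]
Suppose $\Sigma$ is inverse closed and contains a letter for the identity. Give the letters positive probabilities, equal on inverse letters, with at least $1/2$ on the identity letter. A {\em random word} has independent letters. Let $p_n(g)$ be the probability that a random word of length $n$ represents $g$. Put $p_n=p_n(1)$ and $\rho=\lim p_n^{1/n}$.
\end{defn}

\begin{defn}[Baumslag-Solitar group]
For nonzero integers $p,q$, the group {\rm BS}$(p,q)$ is $\langle a,t\;|\;ta^pt^{-1}=a^q\rangle$.
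\end{defn}

The paper is organised as follows. Section \ref{sect:trees} describes derivation trees. In Section \ref{sect:random} we prove the bound on return probabilities. Sections \ref{sect:word} and \ref{sect:plane} deal with $\Z^2$, and do not depend on Section \ref{sect:random}. In Section \ref{sect:main} we prove the main theorem, and in the last section we apply it to the Baumslag-Solitar groups.

\section{Derivation trees}\label{sect:trees}

Fix an indexed grammar for the word problem of $G$, and let $N=|V|$. A derivation of a loop $w$ is recorded by a finite tree. Each {\em node} is labelled by a nonterminal with a stack, and the letters of $w$ hang below the nodes. An {\em item} is a node or a letter. An item $x$ yields an interval $I(x)$ of positions in $w$, and the group element spelled there is its {\em value} $\val(x)$. The {\em height} of a node is the length of its stack. Nodes are {\em disjoint} if none of them lies below another.

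\begin{lem}[Labels determine values]\label{lem:value}
If a node has label $A\sigma$, then every word over $\Sigma$ derived from $A\sigma$ represents the value of this node. In particular, nodes with the same label have the same value.
\end{lem}

\pf Substituting the word for the factor below the node gives another loop. Now cancel the parts of the two loops that agree. $\Box$

\begin{defn}[Cut]
Let $x$ be a node of height $h$, and let $0\leq i\leq h$. Follow each branch down from $x$, stopping at the first node of height $i$, or at a letter if no such node is met. The items reached form the {\em $i$-cut} of $x$. If $h>0$, the $(h-1)$-cut is the {\em next cut} of $x$.
\end{defn}

The intervals of the items in a cut partition $I(x)$. All nodes in the cut carry the same stack $\sigma$, namely the bottom $i$ symbols of the stack of $x$. The part of the tree between $x$ and the cut never reads $\sigma$, so it remains a derivation when $\sigma$ is replaced by any other stack. For $j<i$, the $j$-cut of $x$ is obtained from the $i$-cut by replacing each node by its own $j$-cut.

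We will split a loop into pieces by deleting the long nodes of a cut. Suppose that certain intervals have been declared {\em long}, in such a way that a long interval has at least two letters, and any interval containing a long one is long. A node is long if its interval is.

\begin{defn}[Hole; Region]
The {\em holes} of a node $x$ are the long nodes in its next cut. A node of height $0$ has no holes. The {\em region} $\Omega(x)$ is $I(x)$ with the intervals of the holes removed.
\end{defn}

So the region of the root is everything, and $\Omega(x)=I(x)$ when $x$ is not long.

\begin{lem}[Splitting a region]\label{lem:split}
If $x$ is long and $\Omega(x)$ is not empty, then there are nodes $y_0,\ldots,y_r$ strictly below $x$ with
\[\Omega(x)=\Omega(y_0)\sqcup\cdots\sqcup\Omega(y_r),\qquad \Omega(y_j)=\Omega(x)\cap I(y_j)\ \text{ for } j\geq1.\]
Here $r$ is either $1$ or the number of holes of $y_0$.
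\end{lem}

\pf The production at $x$ is not $A\ra s$, since $x$ is long. It is not a pop, since then the child would be a hole and $\Omega(x)$ would be empty. If it is $A\ra BC$, let $y_0,y_1$ be the children. If it is a push, let $y_0$ be the child and let $y_1,\ldots,y_r$ be the holes of $y_0$. These holes have the same height as $x$, and the holes of $x$ are exactly the holes of $y_1,\ldots,y_r$. $\Box$

\section{Random loops}\label{sect:random}

The difficulty with indexed grammars is that a cut can contain any number of nodes. However these nodes have at most $N$ different values. We show that in a random loop only polynomially many values are likely to be repeated, so that the repeated nodes can be described with little information.

Let $P$ be the operator on $\ell^2(G)$ given by convolution with $p_1(\cdot)$, and let $\tr(T)=\langle T\delta_1,\delta_1\rangle$ be the trace on the group von Neumann algebra. Then $P$ is a positive operator and $p_n=\tr(P^n)$. So the $p_n$ are the moments of a probability measure on $[0,\infty)$. By the Cauchy-Schwarz inequality, the ratios $p_{n+1}/p_n$ are non-decreasing. Their limit is $\rho$.

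\begin{lem}[Closing up]\label{lem:close}
Fix $g_0,\ldots,g_r\in G$, and let $u_1,\ldots,u_r$ be independent random words of given lengths, with total length $m$. The probability that $g_0u_1g_1\cdots u_rg_r=1$ in $G$ is at most $p_m$.
\end{lem}

\pf We may assume that all the lengths $m_i$ are positive and, by conjugating, that $g_0=1$. The probability is $\tr(T_1\cdots T_r)$, where $T_i$ is the product of $P^{m_i}$ and a unitary translation operator. The noncommutative H\"older inequality \cite{FK} states that
\[|\tr(T_1\cdots T_r)|\leq\prod_i\tr(|T_i|^{s_i})^{1/s_i}\quad\text{ when }\quad\sum_i1/s_i=1.\]
With $s_i=m/m_i$ the right side is $\prod_i p_m^{m_i/m}=p_m$. $\Box$

Fix $n\geq4$. Put $h=\lfloor n/2\rfloor$ and $\lambda=p_{h+1}/p_h$. Since the ratios are non-decreasing,
\begin{equation}\label{eq:ratio}
p_m\leq\lambda^m\quad\text{ and }\quad p_{n-m}\leq\lambda^{-m}p_n\qquad\text{ for }0\leq m\leq h.
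\end{equation}

\begin{defn}[Popular; Good]
An element $g$ is {\em popular} if $\lambda^{-l}p_l(g)\geq n^{-7}$ for some $0\leq l\leq n/4$. A loop of length $n$ is {\em good} if no unpopular element is represented by six disjoint factors of it.
\end{defn}

\begin{lem}[Most loops are good]\label{lem:good}
There are at most $n^{15}$ popular elements. A random word of length $n$ is a good loop with probability at least $p_n/2$.
\end{lem}

\pf Put $f_l(g)=\lambda^{-l}p_l(g)$. For $l\leq n/4$ we have $\sum_gf_l(g)^2=\lambda^{-2l}p_{2l}\leq1$ by (\ref{eq:ratio}). So each $l$ contributes at most $n^{14}$ popular elements.

Suppose a loop has six disjoint factors representing one unpopular element. They are not empty, since the identity is popular. The three shortest have lengths $l_1,l_2,l_3\leq n/4$, with total $m\leq n/2$. Fix the positions of these three, which can be done in at most $n^6$ ways. By Lemma \ref{lem:close} and (\ref{eq:ratio}), the probability of such a loop is at most
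\[\sum_{g\text{ unpopular}}p_{l_1}(g)p_{l_2}(g)p_{l_3}(g)\,p_{n-m}
\leq p_n\,n^{-7}\sum_gf_{l_2}(g)f_{l_3}(g)\leq n^{-7}p_n.\]
So the loops that are not good have total probability at most $p_n/n$. $\Box$

\begin{lem}[Exchange]\label{lem:exchange}
There are constants $\theta>0$, $k$ and $E$ with the following property. For all large $n$, each good loop $w$ of length $n$ can be given one of at most $n^E$ {\em signatures}, and a factorisation
\[w=u_0v_1u_1\cdots v_ru_r,\qquad r\leq k,\qquad\theta n\leq|v_1|+\cdots+|v_r|\leq(1-\theta)n.\]
The signature determines $r$, and if $w'=u_0'v_1'u_1'\cdots v_r'u_r'$ has the same signature as $w$, then $u_0v_1'u_1\cdots v_r'u_r$ is a loop.
\end{lem}

\pf Put $\theta=1/\big(2(5N+1)(5N+2)\big)$, and call an interval long if it has at least $\theta n$ letters. Choose a derivation tree for $w$, and call a node popular if its value is. Since $w$ is good, Lemma \ref{lem:value} shows that any cut contains at most $5N$ unpopular nodes.

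Suppose first that some node with between $\theta n$ and $(1-\theta)n$ letters is popular or has height $0$. Take $r=1$, let $v_1$ be the factor below this node, and let the signature be its value. There are at most $n^{15}+N$ such signatures, and the exchange property is clear.

Now suppose there is no such node. Then every hole of a node is unpopular, except perhaps for one with more than $(1-\theta)n$ letters. So each node has at most $5N+1$ holes. Start at the root. While the region has more than $n/2$ positions, split it by Lemma \ref{lem:split} and move to the largest part. We arrive at a node $x$ with
\[(5N+1)\theta n\leq|\Omega(x)|\leq n/2.\]
Its height is positive, since otherwise $I(x)=\Omega(x)$ and we would be in the first case. So its label has the form $Af\sigma$. Its holes have at most $(1-\theta)n$ letters, so all of them are unpopular.

Let $y_1,\ldots,y_{r-1}$ be all the unpopular nodes in the next cut of $x$, from left to right. Let $u_j$ be the factor below $y_j$, and let $u_0$ and $u_r$ be the parts of $w$ before and after $I(x)$. The factors $v_j$ in between make up $\Omega(x)$ with at most $5N$ intervals removed, none of them long. So their total length is between $\theta n$ and $n/2$. The signature consists of
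\be
\item the symbols $A$ and $f$,
\item the list of nonterminals of $y_1,\ldots,y_{r-1}$,
\item the set of pairs (nonterminal, value) of the popular nodes in the cut.
\ee
The third entry is a partial function from $V$ to the popular elements, so the number of signatures is polynomial in $n$.

Let $w'$ have the same signature, obtained from a node $x'$. Take the part of its tree between $x'$ and the next cut of $x'$, and graft it into the tree of $w$ in place of the subtree at $x$. Its unfinished nodes now carry the stack $\sigma$. Finish the one that came from $y_j'$ with the subtree at $y_j$. Finish one that came from a popular node with the subtree at a node having the same nonterminal in the next cut of $x$. By the third entry of the signature, such a node exists and has the same value. The result derives a word which is equal in $G$ to $u_0v_1'u_1\cdots v_r'u_r$, so this is a loop. $\Box$

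\begin{thm}\label{thm:walk}
If a finitely generated group has an indexed word problem, then there is a constant $D$ such that
\[n^{-D}\rho^n\leq p_n\leq\rho^n\qquad\text{ for all }n\geq2.\]
\end{thm}

\pf The upper bound holds because the ratios $p_{n+1}/p_n$ are at most $\rho$.

Sort the good loops of length $n$ into classes by their signature and the lengths of all the factors in Lemma \ref{lem:exchange}. There are polynomially many classes. For one class, let $X$ be the set of tuples $(v_j)$ that occur, let $Y$ be the set of tuples $(u_j)$ that occur, and let $m=\sum|v_j|$. Every member of $X$ forms a loop with every member of $Y$. Fixing one member of $Y$, Lemma \ref{lem:close} shows that $X$ has probability at most $p_m$. In the same way $Y$ has probability at most $p_{n-m}$. The two tuples are independent, so the class has probability at most $p_mp_{n-m}$.

By Lemma \ref{lem:good} there are therefore constants $F,n_0$ such that, for each $n\geq n_0$,
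\[p_n\leq n^Fp_mp_{n-m}\qquad\text{ for some }m\text{ with }\theta n\leq m\leq(1-\theta)n.\]
Put $q_n=p_n/\rho^n$ and $z_n=(n/\theta^2)^Fq_n$. Since $m(n-m)\geq\theta^2n^2$, the inequality gives $z_n\leq z_mz_{n-m}$.

Suppose that $q_l\leq\frac12(\theta^3/l)^F$ for some $l\geq n_0$. The sequence $q_n$ is non-increasing, so $z_n\leq1/2$ for $l\leq n\leq l/\theta$. For larger $n$, both $m$ and $n-m$ lie between $l$ and $n-1$. By induction $z_n\leq2^{-\theta n/l}$ for all $n\geq l$. This contradicts $q_n^{1/n}\ra1$. Hence $q_l>\frac12(\theta^3/l)^F$ for all $l\geq n_0$, which gives the lower bound. $\Box$

\begin{cor}\label{cor:nilpotent}
A finitely generated amenable group with an indexed word problem is virtually nilpotent.
\end{cor}

\pf By Kesten's theorem \cite{Kesten}, $\rho=1$ for an amenable group, so $p_n\geq n^{-D}$. But if a finitely generated group is not virtually nilpotent, then $p_n=O(n^{-d})$ for every $d$. This is Varopoulos's bound \cite[Chapter VI]{VSC} combined with Gromov's polynomial growth theorem \cite{Gromov,DW}. $\Box$

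\section{A word with no decomposition}\label{sect:word}

Theorem \ref{thm:walk} does not exclude $\Z^2$, where $p_n$ has order $1/n$. For this group we use an explicit word over $\{a,b,c\}$. This section concerns the word alone, and the next connects it to grammars. Fix an integer $k\geq1$.

\begin{defn}[Balanced; Decomposition]
A set of positions in a word is {\em balanced} if it is a union of at most $k$ intervals, and its numbers of $a$'s, $b$'s and $c$'s differ by at most $k$. A {\em $k$-decomposition} of the word is a finite binary tree of balanced sets such that
\be
\item the root is the set of all positions, and each leaf has at most one element,
\item each set that is not a leaf is the disjoint union of its two children, and one child is its intersection with an interval.
\ee
\end{defn}

Put $J=8k+2$, $C=8k+3$, $m_0=1$, $h_0=0$ and $v_0=c$. Let $x_j$ be the letter $a$ for odd $j$, and $b$ for even $j$. For $q=0,\ldots,4k$ in turn, define
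\[h_j=10k(m_q+h_{j-1}),\qquad n_j=100k2^jh_j,\qquad u_j=v_{j-1}^{n_j},\qquad v_j=u_j\,x_j^{h_j}\,u_j\]
for $j=2q+1$ and $j=2q+2$, and then
\[m_{q+1}=30k\,|v_{2q+2}|\,C^{J+2}+2m_q.\]
Most letters of $v_J$ are $c$. Let
\[W=a^i\,v_J^{\,e}\,b^{i'},\]
where $e>2^{m_{4k+1}}$, and $i,i'>0$ are chosen so that the three letters occur equally often in $W$. The factors $x_j^{h_j}$ are the {\em spikes of level $j$}. The two outer powers are the spikes of level $J+1$. For $j\leq J$, a spike of level $j$ is separated from every other spike of level at least $j$ by at least $n_j$ letters $c$.

\begin{lem}[Spikes are sparse]\label{lem:sparse}
\be
\item Let $0\leq j\leq J$. If a union of $r$ intervals of $W$ contains $t$ letters $c$, then at most $t/100+2rh_j$ of its letters lie in spikes of level at most $j$.
\item No proper nonempty factor of $W$ has equally many $a$'s, $b$'s and $c$'s.
\ee
\end{lem}

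\pf The set in (1) meets at most $r+t/n_l$ spikes of level $l$. Now use $\sum h_l/n_l\leq1/100$ and $h_1+\cdots+h_j\leq2h_j$.

Suppose a factor has $t>0$ of each letter. If it meets both outer spikes, then the rest of $W$ has no $c$, and so is empty. Otherwise let $S$ be a spike of highest level that it meets. The spikes of the other letter that it meets have lower level. Because $S$ is present, it meets at most $t/n_l$ spikes of any lower level $l$. So the other letter occurs at most $t/100$ times, a contradiction. $\Box$

Suppose $W$ has a $k$-decomposition. We may assume all its sets are nonempty. It has more than $2^{m_{4k+1}}$ leaves, so it has a branch $U_0\supset U_1\supset\cdots$ with more than $m_{4k+1}$ steps. {\em Step $t$} removes the nonempty balanced set $U_{t-1}\setminus U_t$. Let $\tau(x)$ be the step at which the position $x$ is removed, or $\infty$ if it never is. Join the ends of $W$ through one extra position with $\tau=0$, so that the positions form a circle.

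\begin{defn}[Window; Front]
The {\em window} $(s,t]$ consists of steps $s+1,\ldots,t$, and has length $t-s$. For this window a position is {\em gone} if $\tau\leq s$, {\em active} if $s<\tau\leq t$, and {\em kept} if $\tau>t$. A {\em front} is an arc with one end gone, the other end kept, and all positions in between active. These active positions, if any, are the {\em letters} of the front. A front is {\em plain} if none of its letters is $c$.
\end{defn}

Each front contains its own boundary point of $U_s$, so there are at most $2k$ fronts. The letters of a plain front lie in a single spike. Any arc from a gone position to a kept one contains a front. So each front of a window contains a front of any subwindow, and the latter is plain if the former is.

\begin{lem}[A steady window]\label{lem:steady}
For some $q\leq4k$ there is a window $X=(s,t]$ of length $m_{q+1}$ with the following properties, where $m=m_q$.
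\be
\item Every position removed during $(s+m,t-m]$ is a letter of a front of $X$.
\item If $x,y$ are letters of a front, with $x$ nearer the gone end, then $\tau(x)\leq\tau(y)+m$.
\item If $x,y$ are letters of a non-plain front and lie in the same spike, then $|\tau(x)-\tau(y)|\leq m$.
\ee
\end{lem}

\pf Let the {\em score} of a window be its number of fronts plus its number of plain fronts. This lies between $0$ and $4k$, and does not decrease on passing to a subwindow. So the greatest score among windows of length $m_q$ is non-increasing in $q$, and is the same for $q$ and $q+1$ for some $q\leq4k$. Let $X$ have length $m_{q+1}$ and the greatest score. Then a subwindow of length $m$ has exactly one front inside each front of $X$, and no others. Moreover none of its plain fronts lies in a non-plain front of $X$.

If (1) fails, the position lies in an arc of active positions whose two neighbours are both kept or both gone. This arc gives an extra front for $(t-m,t]$ or for $(s,s+m]$ respectively. If (2) fails, then for $(\tau(y),\tau(y)+m]$ the position $x$ is kept and $y$ is gone, giving three fronts inside one front of $X$. If (3) fails, say $\tau(y)>\tau(x)+m$, then $(\tau(x),\tau(x)+m]$ has a plain front between $x$ and $y$. $\Box$

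\begin{prop}\label{prop:nodec}
The word $W$ has no $k$-decomposition.
\end{prop}

\pf Suppose it has one, and take $X$, $q$ and $m$ from Lemma \ref{lem:steady}. From now on fronts are those of $X$. The kept positions cut the circle into arcs. Each arc holds either no fronts or exactly two, which we call {\em partners}. By the second condition on a decomposition, each step of $X$ removes positions from only one of these arcs. So each step in $(s+m,t-m]$ removes letters from only one pair of partners.

Let $B$ be the set of letters removed from a pair of partners during at most $4m$ consecutive steps in $(s+m,t-m]$. It is a union of at most $4k$ intervals. It is also a union of whole steps, so its letter counts differ by at most $4km$. Lemma \ref{lem:sparse}(1) now gives the following, for $0\leq j\leq J$.
\begin{itemize}
\item[$(*)$] If one of $a,b$ occurs in $B$ only in spikes of level at most $j$, then no letter occurs in $B$ more than $9k(m+h_j)$ times.
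\end{itemize}

Next we choose a level. For a subwindow $Y$ of $(s+m,t-m]$, let $l(Y)$ be the highest level of a spike that loses a letter from a non-plain front during $Y$, or $0$ if there is none. Put $m'=30k|v_{2q+2}|$, so $m'>4m$. Start with $Y=(s+m,t-m]$, which has length $m'C^{J+2}$, and divide it into $C$ equal parts. If some part has a smaller value of $l$, replace $Y$ by that part and repeat. After at most $J+1$ replacements we have a window $Y$ whose $C$ parts have length at least $m'$ and all have the value $l=l(Y)$.

The set removed during one part has at least $m'$ letters and is a difference of two balanced sets. So one of its at most $2k$ intervals has more than $2|v_{2q+2}|$ letters $c$. This interval lies in a non-plain front and contains a copy of $v_{2q+2}$. Hence $l\geq2q+2$.

Each of the $4k+1$ even-numbered parts removes a letter of a level $l$ spike from a non-plain front. By Lemma \ref{lem:steady}(3), no two of them do so for the same spike and front. So some non-plain front $Z$ loses letters from three different spikes of level $l$ in these parts. In particular $l\leq J$. Let $S$ be the middle spike, and let $Z'$ be the partner of $Z$. By Lemma \ref{lem:steady}(2), all of $S$ and the copies of $u_l$ beside it are removed at least $3m$ steps away from the ends of $Y$.

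The spike $S$ is removed within $m+1$ consecutive steps, and $h_l>9k(m+h_{l-1})$. By $(*)$, these steps also remove from $Z$ or $Z'$ a letter $x_{l-1}$ of a spike of level at least $l$. This level must exceed $l$, since spikes of level $l$ use the other letter. By the definition of $l$, the front $Z'$ is therefore plain, and all its letters are $x_{l-1}$.

Now let $S'$ be a spike of level $l-1$ in the middle of a copy of $u_l$ beside $S$. It too is removed within $m+1$ consecutive steps, and $h_{l-1}>9k(m+h_{l-2})$. By $(*)$, these steps remove from $Z$ or $Z'$ a letter $x_l$ of a spike of level at least $l$. This letter cannot be in $Z'$, so it is in $Z$. Between it and $S'$ there are at least $n_l/2$ letters $c$, and by Lemma \ref{lem:steady}(2) all of them are removed within $3m+1$ consecutive steps of $Y$. Every letter $x_l$ that these steps remove from $Z$ or $Z'$ comes from $Z$, and so from a spike of level at most $l$. Then $(*)$ gives $n_l/2\leq9k(m+h_l)$, which is false. $\Box$

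\section{Counter and not indexed}\label{sect:plane}

Let $a,b,c$ be three unit vectors in the plane with sum zero. They generate $\Z^2$ as a monoid, and the loops are the words with equally many of each letter. Suppose that an indexed grammar generates this language. We will build a loop that follows a large copy of $W$, with small teeth added, and show that its regions give a decomposition of $W$. The teeth serve to bound the number of holes.

We first record the linear algebra of the grammar. For a stack $\sigma$, let $V_\sigma$ be the set of $B\in V$ such that $B\sigma$ derives a terminal word, and let $\val(B\sigma)$ be the value of one such word. Let $V'_\sigma$ be the set of $B$ such that the start symbol derives $u\,B\sigma\,v$ for some terminal words $u,v$.

\begin{defn}[Type; Relation]
The {\em type} of $\sigma$ is the pair $(V_\sigma,V'_\sigma)$. A {\em relation at $\sigma$} is an integer vector $\lambda$, indexed by $V_\sigma\cup\Sigma$, such that
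\[\sum_B\lambda_B\val(B\sigma')+\sum_{s\in\Sigma}\lambda_s\,s=0\]
for every stack $\sigma'$ of the same type as $\sigma$.
\end{defn}

Write $m(x,i)$ for the vector that counts the nonterminals and letters in the $i$-cut of $x$.

\begin{lem}[Relations]\label{lem:rel}
There is a constant $K$ such that the following hold in every derivation tree.
\be
\item If $x,x'$ have the same label, then $m(x,i)-m(x',i)$ is a relation at the stack of their $i$-cuts.
\item Every relation is a sum of relations of $\ell^1$-norm at most $K$, with no cancellation in any coordinate.
\item If $x,x'$ have the same label, then the items of their $i$-cuts can be sorted into groups of at most $K$, so that in each group the items from $x$ and the items from $x'$ have the same total value.
\item If all but $r$ items in the next cut of a node have values of norm at most $\eta$, then these small items have total value of norm at most $(r+1)K\eta$.
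\ee
\end{lem}

\pf Let $x$ have label $A\phi\sigma$ with $\phi$ nonempty, and let $\alpha,\beta$ be two words over $V_\sigma\cup\Sigma$ derived from $A\phi$. The nearest ancestor of $x$ of height $|\sigma|$ has a label $B\sigma$ with $B\in V'_\sigma$. From $B$ we can derive $\alpha_1\,A\phi\,\alpha_2$, where $\alpha_1,\alpha_2$ are words over $V_\sigma\cup\Sigma$. If $\sigma'$ has the same type as $\sigma$, we can attach $\sigma'$ to the nonterminals of $\alpha_1\alpha\alpha_2$ and $\alpha_1\beta\alpha_2$ and complete both to loops in the same way. Subtracting their values shows that the count vectors of $\alpha$ and $\beta$ differ by a relation. This proves (1), the case of empty $\phi$ being trivial.

There are finitely many types, and the relations for each form a subgroup of a lattice. By Dickson's lemma, the part of this subgroup in each orthant is a finitely generated monoid. This proves (2). For (3), pair off items with equal symbols as far as possible, and apply (2) to the difference that remains.

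For (4), fix one word $\beta$ as above for each $A$, each single stack symbol $\phi=f$ and each type for which one exists. Group the next cut against $\beta$ as in (3). Only boundedly many groups contain a symbol of $\beta$, and the others have total value zero. So, after enlarging $K$, all but $K$ items of the cut lie in groups of at most $K$ items with total value zero. At most $r$ of these groups contain an item that is not small. $\Box$

We now construct the loop. Put $M=12N2^N$ and $k=8(M+1)^2$, and let $W$ be the word of Section \ref{sect:word}. By Lemma \ref{lem:sparse}(2) it traces a simple closed polygon, with vertices $P_0,\ldots,P_{|W|}=P_0$. Round the corners and approximate by trigonometric polynomials. This gives a simple closed regular analytic curve $\gamma$, parametrised by arc length on $[0,L]$. It has one {\em mark} for each letter of $W$, near the midpoint of that edge, and it stays within distance $1$ of $P_j$ between marks $j$ and $j+1$.

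The curvature of $\gamma$ has finitely many zeros, so $\gamma$ divides into some number $Q$ of strictly convex arcs, each turning through less than $\pi$. There is $0<\kappa<1$ such that every arc of length $l\leq0.6L$ has a chord of length at least $2\kappa l$. Choose $\Delta>0$ so small that the tangent turns by less than $1/100$ along any arc of length $\Delta$, the marks are more than $\Delta$ apart, and $3(M+1)^2K\Delta\leq1$. Then choose $\delta>0$ with $2K\delta<\kappa\Delta$. Put $R=Q(N+1)$ and $r=2KR+1$.

For each multiple $z$ of $\delta/2$ in $(0,L)$, taken in increasing order, choose positive numbers
\[d_1\gg l_1\gg d_2\gg l_2\gg\cdots\gg d_r\gg l_r\gg\eta.\]
Each number is to be sufficiently small in terms of everything chosen before it, including the numbers for smaller $z$. At every multiple of $d_j$ in $(0,z)$, insert into $\gamma$ a straight {\em tooth} of length $l_j$ in the direction of the left normal, translating the rest of the path. Finally close the path with a straight segment, and call the result $\Gamma$. Since $l_j\ll d_j$, the total inserted length is negligible compared with $\kappa\delta$. Likewise, the total length of the teeth for values beyond $z$ is negligible compared with any given positive function of the $\eta$ for $z$.

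Choose $\omega>0$ smaller still. For a very large $n$, let $w$ be a loop whose lattice path follows $n\Gamma$, and divide all values by $n$. We can assign to the letters of $w$ consecutive half-open intervals of $\Gamma$, each of length at most $\omega$, so that the value of any factor is within $\omega$ of the displacement of $\Gamma$ along its interval. We may also assume that letters and nodes of height $0$ have values of norm at most $\omega$.

Fix a derivation tree for $w$. For a finite union $D$ of intervals of $\Gamma$, write $|D|$ for its length and $\Gamma(D)$ for its total displacement. The {\em length} of an item $x$ is $|I(x)|$. An item is {\em short} if its length is less than $\delta$, {\em long} if it is at least $\Delta$, and {\em medium} otherwise. A node with length between $\delta$ and $0.6L$ has a value of norm at least $\kappa$ times its length.

\begin{lem}[Few medium nodes]\label{lem:medium}
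No four disjoint medium nodes have the same label.
\end{lem}

\pf Suppose there are four. Let $x$ be the first from the left and $x'$ the third. Neither meets the closing segment. The second node contains a point $z$ as above in its interior, and we use the numbers $d_j,l_j,\eta$ for this $z$. Then $x$ has teeth of all the lengths $l_j$, while the teeth in $x'$ have negligible total length. Implied constants below depend only on $K$ and $R$.

Let $u$ be the unit vector in the direction of the common value, and let $\nu$ be its left normal. Along $I(x)$ and $I(x')$ the tangent to $\gamma$ is within $1/10$ of $u$, and the direction of each tooth is within $1/10$ of $\nu$. Taking the inner product with $u+\nu$ gives
\begin{equation}\label{eq:mono}
\|\Gamma(D)\|\geq|D|/2\qquad\text{ for }D\subseteq I(x)\text{ or }D\subseteq I(x').
\end{equation}

Let $E'(i)$ be the union of the intervals of the items of length at least $\eta$ in the $i$-cut of $x'$. Two disjoint subarcs of one convex arc of $\gamma$ have non-parallel chords. By compactness, if they have length at least $\eta/2$ then their chords differ by an amount bounded below in terms of $\gamma$ and $\eta$. So the items of $E'(i)$ that lie in one convex arc have different values, and there are at most $N$ of them. At most $Q$ items cross from one arc to another. Hence $E'(i)$ has at most $R$ items.

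Let $E(i)$ be the union of the intervals of the items of length at least $3K\eta$ in the $i$-cut of $x$. Group the two cuts by Lemma \ref{lem:rel}(3). By (\ref{eq:mono}), a group that contains an item of $E(i)$ also contains an item of $E'(i)$. So $E(i)$ has at most $KR$ items, and
\begin{equation}\label{eq:sync}
\Gamma(E(i))-\Gamma(E'(i))=O(\eta).
\end{equation}
As $i$ decreases these sets shrink, and $E(i)$ goes from $I(x)$ to the empty set. Applying Lemma \ref{lem:rel}(4) to each item of $E(i)$, and then (\ref{eq:mono}), we see that $|E(i)\setminus E(i-1)|=O(\eta)$.

For a tooth $S$ in $I(x)$, let $i^+$ be the least height with $S\subseteq E(i^+)$, and let $i^-$ be the greatest height with $S\cap E(i^-)$ empty. Suppose $S$ has length $l_j$ with $j<r$. Put
\[D=E(i^+)\setminus E(i^-),\qquad D'=E'(i^+)\setminus E'(i^-).\]
The inner product of $\nu-u$ with the direction of $\Gamma$ lies in $[0.8,1.2]$ on teeth, and in $[-1.2,-0.8]$ elsewhere. So $\langle\Gamma(D'),\nu-u\rangle\leq O(\eta)$, and by (\ref{eq:sync}) the same holds for $D$. Since $D$ contains $S$, the part of $D$ outside the teeth has length at least $l_j/2$. As $D$ has at most $2KR$ intervals and $d_{j+1}\ll l_j$, one of them contains a whole tooth of length $l_{j+1}$. The range $[i^-,i^+]$ for this new tooth lies inside the range for $S$.

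Starting from any tooth of length $l_1$ in $I(x)$, we obtain $r$ different teeth with nested ranges. Since $l_r\gg\eta$, there is a height $i$ strictly inside the last range. Then $E(i)$ meets each of the $r$ teeth without containing it, so it has an endpoint inside each. But it has at most $2KR<r$ endpoints. $\Box$

\begin{lem}[Few long nodes]\label{lem:long}
A family of disjoint long nodes with the same stack has at most $M$ members.
\end{lem}

\pf At most one member is longer than $0.6L$. Discard it, and call the remaining family $\mathcal F$. Let $\mathcal F_i$ be the set of nodes in the $i$-cuts of its members. These nodes are disjoint and have the same stack, so by Lemma \ref{lem:medium} at most $3N$ of them are medium. Short items have values of norm at most $2\delta$, and long nodes in $\mathcal F_i$ have values of norm greater than $2K\delta$. All nodes in $\mathcal F_0$ are short.

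Let $H_i$ be the subspace of $\Q^{V\cup\Sigma}$ spanned by the letters, the nonterminals of the short nodes in $\mathcal F_i$, and the differences $m(x,i)-m(x',i)$ for nodes $x,x'\in\mathcal F_j$ with the same label and $j>i$. Say that $x\in\mathcal F_j$ is {\em dead at} $i\leq j$ if $m(x,i)\in H_i$.

Define a linear map $\pi_i$ which fixes the letters and sends each nonterminal occurring in $\mathcal F_i$ to $m(y,i-1)$, for some node $y\in\mathcal F_i$ with that nonterminal. Other nonterminals go to zero. Then $\pi_i(m(x,i))\equiv m(x,i-1)$ modulo $H_{i-1}$, and $\pi_i(H_i)\subseteq H_{i-1}$. So a node that is dead at $i$ is dead at all lower heights. Every node is dead at $0$. Let the {\em death height} of a node be the greatest height at which it is dead. We need three facts.

First, a long node of $\mathcal F_i$ is not dead at $i$. Otherwise, by Lemma \ref{lem:rel}(1), there is a relation involving its nonterminal and otherwise only letters and nonterminals of short nodes. By Lemma \ref{lem:rel}(2) there is one of norm at most $K$, so the value of the node has norm at most $2K\delta$, which is false.

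Second, nodes of height at least $i$ that are not dead at $i$ have at most $N$ different death heights. For take such nodes with distinct death heights, and suppose their vectors $m(x,i)$ are linearly dependent modulo $H_i$. The maps $\pi$ carry this dependence to all lower heights. Among the nodes involved, consider the one with the lowest death height $d$. At height $d+1$ all the others are dead, so it is dead too, a contradiction. Thus the vectors are independent in a space of dimension at most $N$.

Third, let $x$ be long with death height $i$, and suppose its $i$-cut and $(i+1)$-cut contain no medium node. Then its $i$-cut contains at least two long nodes. For if there were exactly one, it would be dead at $i$. Suppose there were none. Since $x$ is not dead at $i+1$, its $(i+1)$-cut contains a long node, and the next cut of that node consists of short items. This contradicts Lemma \ref{lem:rel}(4).

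Now start with the family $\mathcal F$ and let $i$ decrease to $0$. At stage $i$, replace each member whose death height is $i$ by the long nodes in its $i$-cut. The members remain disjoint, and at the end none are left. After each stage they fall into at most $N$ classes according to death height. By the third fact, a class of $t$ members is replaced by at least $2(t-6N)$ nodes.

Put $e_j=12N2^{N-j}$ and $T_j=e_1+\cdots+e_j$, so that $T_N-T_j=e_j-12N$. Suppose $|\mathcal F|\geq T_N$. We claim that after every stage there is some $1\leq j\leq N$ for which the $j$ largest classes have at least $T_j$ members in total. Initially $j=N$ works. Before a given stage, take the least such $j$. If none of these $j$ classes is replaced, the claim persists. If one of them is replaced, then it has $t\geq e_j$ members by the minimality of $j$. Afterwards the family has at least
\[T_j-t+2(t-6N)\geq T_j+e_j-12N=T_N\]
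members, and the claim holds with $j=N$. So the family never becomes empty, a contradiction. Hence $|\mathcal F|<T_N<M$. $\Box$

\begin{thm}\label{thm:plane}
The word problem of $\Z^2$ is not indexed.
\end{thm}

\pf Suppose it is, and take $W$, $w$ and the derivation tree as above. By Lemma \ref{lem:long} every node has at most $M$ holes. So every region is a union of at most $M+1$ intervals, and by Lemma \ref{lem:rel}(4) its displacement has norm at most $3(M+1)K\Delta$. For a node of height $0$ this bound holds by the choice of $w$.

Starting at the root, apply Lemma \ref{lem:split} repeatedly, each time removing the parts $\Omega(y_j)$ with $j\geq1$ one at a time. This gives a finite binary tree of sets, in which each set is split into its intersection with an interval and the remainder. The leaves are empty or are intervals of length less than $\Delta$, so each holds at most one mark. Every set in the tree is a union of at most $M+1$ regions. So it has at most $(M+1)^2$ intervals, and its displacement has norm at most $1$.

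Replace each set by the set of positions of $W$ whose marks it holds. Between marks $j$ and $j+1$ the path $\Gamma$ is within distance $2$ of $P_j$, so the displacement of each interval changes by at most $4$. The letters of $W$ in each new set therefore sum to a vector of norm at most $5(M+1)^2$, and their counts differ by at most $8(M+1)^2=k$. We have constructed a $k$-decomposition of $W$, contrary to Proposition \ref{prop:nodec}. $\Box$

The word problem of $\Z^2$ is accepted by a blind automaton with two counters. So although every 1-counter language is context-free \cite{Elder}, a 2-counter language need not even be indexed.

\section{The main theorem}\label{sect:main}

\begin{thm}\label{thm:main}
A finitely generated amenable group has an indexed word problem if and only if it is virtually cyclic.
\end{thm}

\pf A virtually cyclic group has a context-free word problem \cite{MS}, and this is indexed. Conversely, let $G$ be amenable with an indexed word problem. By Corollary \ref{cor:nilpotent} it is virtually nilpotent. A finitely generated virtually nilpotent group either is virtually cyclic or contains $\Z^2$. Since the property passes to finitely generated subgroups, Theorem \ref{thm:plane} rules out the second case. $\Box$

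\begin{cor}\label{cor:sub}
If a finitely generated group has an indexed word problem, then all its finitely generated amenable subgroups are virtually cyclic.
\end{cor}

In particular, no group of intermediate growth has an indexed word problem, and for solvable groups the indexed and context-free word problems coincide.

\section{Baumslag-Solitar groups}

\begin{thm}
A finitely generated group that contains a Baumslag-Solitar group does not have an indexed word problem.
\end{thm}

\pf If $|p|=1$ or $|q|=1$, then BS$(p,q)$ is solvable and not virtually cyclic. Otherwise put $g=atat^{-1}$. The element $a^q$ commutes with $a$ and with $tat^{-1}$, so it commutes with $g$. By Britton's Lemma no nonzero power of $g$ lies in $\langle a\rangle$, so $a^q$ and $g$ generate $\Z^2$. In both cases Corollary \ref{cor:sub} applies. $\Box$

Thus BS$(1,2)$ has a 1-counter language of geodesic normal forms \cite{Elder}, while its word problem is not even indexed. Our arguments do not decide whether every group with an indexed word problem is virtually free. They show that a counterexample must be non-amenable, must have only virtually cyclic finitely generated amenable subgroups, and must satisfy the estimate of Theorem \ref{thm:walk}.

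\begin{thebibliography}{99}

\bibitem{Aho} A. V. Aho, Indexed grammars---an extension of context-free grammars, {\em J. ACM} 15 (1968), 647--671.

\bibitem{BEEGL} A. Bishop, M. Elder, A. Evetts, P. Gallot and A. Levine, On groups with EDT0L word problem, arXiv:2505.20057.

\bibitem{CEF} L. Ciobanu, M. Elder and M. Ferov, Applications of L systems to group theory, {\em Internat. J. Algebra Comput.} 28 (2018), 309--329.

\bibitem{DW} L. van den Dries and A. J. Wilkie, Gromov's theorem on groups of polynomial growth and elementary logic, {\em J. Algebra} 89 (1984), 349--374.

\bibitem{Dunwoody} M. J. Dunwoody, The accessibility of finitely presented groups, {\em Invent. Math.} 81 (1985), 449--457.

\bibitem{Elder} M. Elder, A context-free and a 1-counter geodesic language for a Baumslag-Solitar group, {\em Theoret. Comput. Sci.} 339 (2005), 344--371.

\bibitem{ElderG} M. Elder, $G$-automata, counter languages and the Chomsky hierarchy, arXiv:math/0508166.

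\bibitem{FK} T. Fack and H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, {\em Pacific J. Math.} 123 (1986), 269--300.

\bibitem{Gilman} R. H. Gilman, Formal languages and their application to combinatorial group theory, in {\em Groups, Languages, Algorithms}, Contemp. Math. 378, Amer. Math. Soc., 2005, 1--36.

\bibitem{GS} R. H. Gilman and M. Shapiro, On groups whose word problem is solved by a nested stack automaton, arXiv:math/9812028.

\bibitem{Gromov} M. Gromov, Groups of polynomial growth and expanding maps, {\em Publ. Math. IH\'ES} 53 (1981), 53--73.

\bibitem{KS} M. Kanazawa and S. Salvati, MIX is not a tree-adjoining language, in {\em Proc. 50th Annual Meeting of the Association for Computational Linguistics}, 2012, 666--674.

\bibitem{Kesten} H. Kesten, Full Banach mean values on countable groups, {\em Math. Scand.} 7 (1959), 146--156.

\bibitem{KN} E. Kushilevitz and N. Nisan, {\em Communication Complexity}, Cambridge University Press, 1997.

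\bibitem{MS} D. E. Muller and P. E. Schupp, Groups, the theory of ends, and context-free languages, {\em J. Comput. System Sci.} 26 (1983), 295--310.

\bibitem{Salvati} S. Salvati, MIX is a 2-MCFL and the word problem in $\Z^2$ is captured by the IO and the OI hierarchies, {\em J. Comput. System Sci.} 81 (2015), 1252--1277.

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, {\em Analysis and Geometry on Groups}, Cambridge University Press, 1992.

\bibitem{Yuyama} T. Yuyama, On the Kanazawa--Salvati conjecture, arXiv:2609.13871.

\end{thebibliography}

\end{document}
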